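# The strong monodromy conjecture in three variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong monodromy conjecture for every polynomial, and every ideal, in three variables: the poles of the motivic and topological zeta functions, and the real parts of the poles of the $p$-adic zeta functions, are roots of the Bernstein–Sato polynomial. We construct an embedded $\mathbb Q$-resolution on which every candidate pole is a root, so no cancellation of poles has to be analysed. We also prove the strong conjecture for the space monomial curves of Martín-Morales, Veys and Vos, in every embedding dimension.

## 1. Introduction

Let $X$ be a smooth variety of dimension $n$ over a field $k\subset\mathbb C$, and let $\mathfrak a\subset\mathcal O_X$ be a nonzero ideal. For a prime divisor $E$ over $X$, put $N_E=\operatorname{ord}_E\mathfrak a$, and let $\nu_E-1$ be the order of the Jacobian along $E$. For $k=\mathbb C$, a log resolution $\pi$ with components $E_i$ and open strata $E_I^\circ$ defines the local zeta functions

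$$Z^{\rm mot}_x(T)=\mathbb L^{-n}\sum_I[E_I^\circ\cap\pi^{-1}(x)]\prod_{i\in I}\frac{(\mathbb L-1)\mathbb L^{-\nu_i}T^{N_i}}{1-\mathbb L^{-\nu_i}T^{N_i}},\qquad Z^{\rm top}_x(s)=\sum_I\frac{\chi(E_I^\circ\cap\pi^{-1}(x))}{\prod_{i\in I}(\nu_i+N_is)}.$$

The first has coefficients in $\mathcal M_{\mathbb C}=K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$. The global versions omit $\pi^{-1}(x)$.

Let $b_{\mathfrak a}$ be the Bernstein–Sato polynomial of $\mathfrak a$ [BMS]. For $\mathfrak a=(f)$ it is the usual $b_f$. The *strong monodromy conjecture* of Igusa, Denef and Loeser says that every pole $s_0$ is a root of $b_{\mathfrak a}$. Its *weak form* says that $e^{2\pi is_0}$ is a monodromy eigenvalue. See [Ve2] for a survey.

### Previous results

- **Two variables.** Loeser proved the strong form for polynomials [Loe]. Van Proeyen and Veys proved the weak form for ideals [VV].
- **Three variables, special classes.** The weak form is known for superisolated singularities [ACLM], for Newton nondegenerate ones [LVP, BV], and, topologically, for Lê–Yomdin ones [LY]. The strong form is known for homogeneous polynomials whose reduced projective curve has only quasi-homogeneous singularities [H3].
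- **Arbitrary polynomials, special poles.** The strong form holds for poles of order $n$ (Nicaise–Xu [NX]) and of order $n-1$ (Esterov [Es]). For $n=3$ this leaves the simple poles. The recent paper [RP] shows that the log canonical modification of $f$ gives roots of $b_f$, which accounts for certain further poles.
- **Special classes in any dimension.** The strong form holds for monomial ideals [HMY] and hyperplane arrangements ([Wu]; see also the work of Davis and Yang cited there). The weak form holds for simplicial nondegenerate singularities [LPS] and for space monomial curves with a plane semigroup [MMVV].

### New results

**Theorem A.** *The strong monodromy conjecture holds for all ideals, and in particular for all polynomials, in three variables. More precisely:*

1. *Let $X$ be a smooth complex threefold and $x\in X$. Then $Z^{\rm mot}_x(T)$ lies in the ring*
$$\mathcal M_{\mathbb C}\Big[T,\ \frac1{1-\mathbb L^{-\nu}T^N}\ :\ \nu,N\in\mathbb Z_{>0},\ b_{\mathfrak a,x}(-\nu/N)=0\Big],$$
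*and every pole of $Z^{\rm top}_x$ is a root of the local polynomial $b_{\mathfrak a,x}$. The global zeta functions satisfy the same statements with $b_{\mathfrak a}$.*
2. *Let $K$ be any finite extension of any $\mathbb Q_p$. Let $\mathfrak a=(f_1,\dots,f_\ell)\subset K[x_1,x_2,x_3]$ be nonzero, and let $\Psi$ be a Schwartz–Bruhat function. The real part of every pole of $\int_{K^3}\Psi\,\max_i|f_i|^s\,|dx|$ is a root of $b_{\mathfrak a}$. For $\ell=1$, the integrand may also be twisted by a character of the angular component of $f_1$.*

The weak form follows by the theorem of Malgrange and Kashiwara, and by [BMS, Cor. 2.8] for ideals. We make no claim about the orders of the poles.

Theorem A follows from a geometric statement.

**Theorem B.** *Let $X$ be a smooth quasi-projective threefold over $k$. There is a projective birational morphism $V\to X$ over $k$, an isomorphism outside the zero locus of $\mathfrak a$, such that:*

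1. *$\mathfrak a\mathcal O_V$ is invertible;*
2. *$V$ is Zariski locally étale over a split simplicial toric variety, and the components of the divisor of $\mathfrak a\mathcal O_V$ are preimages of toric divisors;*
3. *$b_{\mathfrak a}(-\nu_E/N_E)=0$ for every such component $E$.*

The first step of the proof works in all dimensions.

**Theorem C.** *In any dimension, every boundary divisor $E$ on the log canonical modification of the blow-up of $\mathfrak a$ satisfies $b_{\mathfrak a}(-\nu_E/N_E)=0$.*

**Corollary D.** *The strong monodromy conjecture holds for all the space monomial curves in $\mathbb C^{g+1}$ studied in [MMVV].*

### Method and credit

For principal ideals, Theorem C is due to [RP]. Wu [Wu] used logarithmic Akizuki–Nakano vanishing to produce roots for arrangements, and we use the same vanishing theorem. We give a full proof because we need a stronger statement, Proposition 3.3.

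In dimension two, the log canonical model determines the poles [Ve1]. In dimension three it does not. The reduced zero loci of $x^2+y^2+z^2$ and $x^a(yz-x)^b$ are already log canonical, but they have the further poles $-3/2$ and $-2/(a+b)$. We show that these examples represent the only two phenomena: smoothings of Du Val singularities, and two-parameter smoothings of a node. In each case we find the missing roots by integrating over a vanishing cycle, following the period method of Malgrange and Loeser.

The use of $\mathbb Q$-resolutions to shorten the list of candidate poles follows [MMVV] and [Qu]. Extra poles caused by a Du Val point were observed for K3 degenerations in [HN].

## 2. Models

Assume that $X$ is quasi-projective. Let $U$ be the complement of the zero locus of $\mathfrak a$, and let $X^+$ be the blow-up of $\mathfrak a$. Put
$$b=b_{\mathfrak a},\qquad R=\{c: b(-c)=0\}.$$
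This is a finite set of positive rational numbers. To show that $c\in R$, we may extend scalars to $\mathbb C$ and restrict to an open subset of $X$.

A *model* is a normal variety $Y$ with a projective birational morphism to $X^+$ that is an isomorphism over $U$. Its *boundary* $D_Y$ is the reduced divisor $Y\setminus U$. Summing over the components of $D_Y$, put
$$F_Y=\sum N_EE,\qquad L_Y=K_{Y/X}+D_Y=\sum\nu_EE.$$
The divisor $F_Y$ is Cartier and is pulled back from $X^+$. The *ratio* of $E$ is $c(E)=\nu_E/N_E$. A model is *admissible* if all its ratios lie in $R$.

We use the terminology of [KM], and call $Y$ lc, dlt or plt when $(Y,D_Y)$ is so. If $Y$ is lc and $\rho:Y'\to Y$ is a morphism of models, then $L_{Y'}\ge\rho^*L_Y$. We call $\rho$ *crepant* if equality holds.

If $Y$ is lc, then $(Y,D_Y-\varepsilon F_Y)$ is klt for small $\varepsilon>0$. Subtracting $\varepsilon F_Y$ does not affect positivity over $X^+$. Hence the relative minimal model program for klt pairs applies ([BCHM]; see [LM] for non-closed fields), and it changes nothing over $U$. Starting from log resolutions, it gives:

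- an lc model $Y_0$ with $L_{Y_0}$ ample over $X^+$, the *log canonical modification*;
- over every lc model, a crepant $\mathbb Q$-factorial dlt model.

## 3. A logarithmic functional equation

In this section $k=\mathbb C$ and $n$ is arbitrary. Shrink $X$ so that it is affine, has étale coordinates $x_1,\dots,x_n$, and $\mathfrak a=(f_1,\dots,f_\ell)$ with all $f_i\neq0$. Restrict all models over one standard chart $X_1^+$ of $X^+$, say the chart where $f=f_1$ generates $\mathfrak a$. Then $U$ becomes $\{f\neq0\}$.

The functions $t_i=f_i/f$, for $i\ge2$, embed $X_1^+$ as a closed subvariety of $A=X\times\mathbb A^{\ell-1}$. Write $x_1,\dots,x_m$ for the resulting coordinates on $A$. With indeterminates $s,\xi_1,\dots,\xi_m$, put
$$\omega=dx_1\wedge\dots\wedge dx_n,\qquad\theta=\sum_{i=1}^m\xi_i\,dx_i,\qquad\nabla=d+s\frac{df}f\wedge{}+\theta\wedge{}.$$

**Lemma 3.1.** *There is $g\in\mathcal O(X_1^+)[s,\xi]$ such that $(b(s)-fg)\,\omega\in\nabla\big(\Omega^{n-1}(U)[s,\xi]\big)$.*

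*Proof.* By [BMS, §2.10], $b(s_1+\dots+s_\ell)\prod f_i^{s_i}$ is a finite sum of terms
$$Q\Big(p(s_1,\dots,s_\ell)\prod_{a_i<0}\binom{s_i}{-a_i}\prod_if_i^{s_i+a_i}\Big).$$
Here $Q$ is a differential operator on $X$, $p$ is a polynomial, and $a\in\mathbb Z^\ell$ has sum $1$.

Substitute $s_i=j_i\in\mathbb N$ for $i\ge2$, and $s_1=s-\sum j_i$. Multiply by $\prod\zeta_i^{j_i}/j_i!$ and sum over all $j$. We have
$$\sum_j\binom jh t^{j-h}\frac{\zeta^j}{j!}=\frac{\zeta^h}{h!}e^{\zeta t},$$
and polynomial factors in $j_i$ act through $\zeta_i\partial_{\zeta_i}$. So no negative powers of the $t_i$ occur, and $b(s)f^se^{\zeta\cdot t}$ is a finite sum of terms
$$Q\big(f^{s+1}p(s,\zeta,t)e^{\zeta\cdot t}\big)$$
with $p$ polynomial. Multiply by $e^{\xi_1x_1+\dots+\xi_nx_n}\omega$, integrate by parts, and rename the $\zeta_i$ as $\xi_{n+1},\dots,\xi_m$. ∎

The primitive in Lemma 3.1 may have poles of high order. We control them with the following theorem [AMPW, Thm. 2.1.1 and Cor. 2.1.2].

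> Let $T$ be smooth and projective over an affine variety, and let $\Delta$ be an snc divisor on $T$. If $H$ is an ample $\mathbb Q$-divisor with fractional part supported on $\Delta$, then $H^q\big(T,\Omega_T^j(\log\Delta)(\lceil H\rceil-\Delta)\big)=0$ for $j+q>\dim T$.

**Lemma 3.2.** *Let $T,\Delta,H$ be as above, with $T$ of dimension $e$ and projective over $A$. Let $\delta$ be an integrable logarithmic connection on $M=\mathcal O_T(-\lceil H\rceil)$, and put*
$$C^\bullet=\big(\Omega_T^\bullet(\log\Delta)\otimes M[\xi],\ \delta+\theta\wedge{}\big).$$
*Then $\mathbb H^i(T,C^\bullet)=0$ for $i<e$, and the map $H^0(T,\Omega_T^e(\log\Delta)\otimes M)\to\mathbb H^e(T,C^\bullet)$ is injective.*

*Proof.* Let $K^\bullet$ have the same terms as $C^\bullet$ and the differential $\theta\wedge$. Then $\mathcal G=R\Gamma(T,K^\bullet)$ is a bounded complex with finitely generated cohomology over the regular ring $\mathcal R=\mathcal O(A)[\xi]=\mathcal O(T^*A)$.

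*The support of $\mathcal G$ has codimension at least $m$.* The Koszul complex $K^\bullet$ is exact at $(z,\xi)$ unless $\theta$ vanishes at $z$ as a logarithmic form. In that case $\xi$ annihilates the image of the tangent space to the stratum of $(T,\Delta)$ through $z$. Refine the strata so that each maps submersively onto a smooth locally closed subvariety of $A$. The support then lies in finitely many conormal bundles, each of dimension $m$.

*The cohomology of $\mathcal G$ lies in degrees $\ge e$.* Grothendieck duality gives
$$\mathcal G^\vee:=R\mathrm{Hom}_{\mathcal R}(\mathcal G,\mathcal R)\simeq R\Gamma\big(T,\mathcal Hom(K^\bullet,\omega_T[\xi])\big)[e-m].$$
The term of the inner complex in degree $-j$ is $\Omega_T^{e-j}(\log\Delta)(\lceil H\rceil-\Delta)[\xi]$. Its $H^q$ vanishes for $q>j$. So $\mathcal G^\vee$ has cohomology in degrees $\le m-e$. These cohomology modules are supported in codimension at least $m$, so their $\mathrm{Ext}^i(-,\mathcal R)$ vanish for $i<m$. Dualizing again proves the assertion.

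Now let $\mathcal F_lC^j$ consist of the sections of degree $\le l+j$ in $\xi$. This filtration is exhaustive, and its graded complex is $K^\bullet$. By induction and passage to the direct limit,
$$\mathbb H^i(C^\bullet/\mathcal F_l)=0\qquad\text{for all } i<e \text{ and all } l.$$
Finally, $\mathcal F_{-e-1}=0$, and $\mathcal F_{-e}$ is $\Omega_T^e(\log\Delta)\otimes M$ placed in degree $e$. These two cases give the two claims. ∎

Choose a log resolution $\pi:Z\to Y_0$ by blow-ups over the non-snc locus. It carries an effective exceptional divisor $B$ with $-B$ ample over $Y_0$. For small rational $\varepsilon>0$, the divisor $H=\pi^*L_{Y_0}-\varepsilon B$ is ample over $A$, and
$$\lceil H\rceil=\lceil\pi^*L_{Y_0}\rceil\le L_Z.$$
Put
$$\mathcal K^j=\Omega_Z^j(\log D_Z)\big(-\lceil\pi^*L_{Y_0}\rceil\big).$$
As a logarithmic form, $\omega$ has divisor $L_Z$. Hence it is a section of $\mathcal K^n$.

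**Proposition 3.3.** *With $g$ as in Lemma 3.1, the class of $(b(s)-fg)\,\omega$ in $\mathbb H^n\big(Z,(\mathcal K^\bullet[s,\xi],\nabla)\big)$ is zero.*

*Proof.* By Lemma 3.2, the specialization of the complex at any $s=s_0\in\mathbb C$ has $\mathbb H^{n-1}=0$. So multiplication by $s-s_0$ is injective on $\mathbb H^n$. Thus $\mathbb H^n$ is torsion-free over $\mathbb C[s]$, and we may tensor with $\mathbb C(s)$.

Let $B'$ be an integral divisor supported on $D_Z$, and let $E=\{z=0\}$ be a component of $D_Z$. On the complex $\Omega_Z^\bullet(\log D_Z)(B')|_E[s,\xi]$, contraction $\iota$ with $z\partial_z$ is well defined and satisfies
$$\iota\nabla+\nabla\iota=N_Es-\operatorname{ord}_EB'.$$
This is the usual residue homotopy [EV, §2]; the regular form $\theta$ has no residue. The right side is invertible in $\mathbb C(s)$.

Adding poles one component at a time, we see that over $\mathbb C(s)$ our complex is quasi-isomorphic to the complex of forms with arbitrary poles on $D_Z$. There the class vanishes by Lemma 3.1. ∎

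**Proof of Theorem C.** Let $E\subset Z$ be the strict transform of a boundary divisor of $Y_0$, and work in a chart that it meets. Put $s_0=-\nu_E/N_E$.

The coefficient of $E$ in $H$ is $\nu_E$. So the connection $d+s_0\,df/f$ on $\mathcal O_Z(-\lceil H\rceil)$ has zero residue along $E$, and it restricts to $E$. The Poincaré residue therefore maps $\mathcal K^\bullet[\xi]$, at $s=s_0$, to $C^\bullet[-1]$. Here $C^\bullet$ is the complex of Lemma 3.2 for $T=E$ and $\Delta=(D_Z-E)|_E$.

The residue kills $fg\omega$. It sends $\omega$ to a nonzero section, whose class is nonzero by Lemma 3.2. Proposition 3.3 now forces $b(s_0)=0$. ∎

**Corollary 3.4.** *Suppose $b(s_0)\ne0$. There are $g\in\mathcal O(X_1^+)$ and a $C^\infty$ form $\eta$ of degree $n-1$ on $U$ such that*
$$(1-fg)f^{s_0}\omega=d(f^{s_0}\eta)\tag{1}$$
*for every local branch of $f^{s_0}$. Locally on $Z$, the form $\eta$ is a sum of products of holomorphic sections of $\mathcal K^\bullet$ with $C^\infty$ forms.*

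*Proof.* Set $s=s_0$ and $\xi=0$ in Proposition 3.3, and divide by $b(s_0)$. Then pass to analytic hypercohomology and compute it with the Dolbeault resolution. ∎

## 4. Local structure of threefold models

From now until §9, $n=3$. Let $Y$ be an lc model over $k$ whose boundary components are $\mathbb Q$-Cartier. Let $y\in D_Y$ be a closed point, and let $D_1,\dots,D_r$ be the components through it, with data $(N_i,\nu_i)$. We use $f$ and $\omega$ from a chart as in §3. Analytic statements refer to a complex point above $y$.

The $D_i$ generate a finite subgroup $\Lambda$ of the class group of $\mathcal O_{Y,y}$. Write $\Lambda$ as a sum of cyclic groups and take the corresponding index-one covers. Over a neighbourhood of $y$, this gives the *boundary cover*
$$W=\operatorname{Spec}\bigoplus_{\lambda\in\Lambda}\mathcal O_Y(\lambda)\longrightarrow Y.$$
It is normal, and it is étale in codimension one and over $U$. Homogeneous elements of nonzero degree are not units at $y$. So there is a single point $w$ over $y$, with the same residue field.

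Each $D_i$ pulls back to a reduced Cartier divisor $\{u_i=0\}$, with $u_i$ homogeneous. Near $w$,
$$f=\text{unit}\cdot\prod u_i^{N_i},\qquad\omega=\prod u_i^{\nu_i-1}\cdot\Omega_W,\tag{2}$$
where $\Omega_W$ generates the canonical sheaf of $W$.

Finite surjections that are étale off the boundary preserve the properties lc and plt in both directions, and lc centres correspond under them [KM, Prop. 5.20 and its proof]. So $(W,\{u_1\cdots u_r=0\})$ is lc. Since $W$ is smooth off this Cartier divisor, it is klt, and hence Cohen–Macaulay.

Call $y$ *toroidal* if $W$ is smooth at $w$ and $u_1,\dots,u_r$ are part of a regular system of parameters. In that case, complete them to a homogeneous system $u_1,u_2,u_3$. Taking degree-zero parts gives a map
$$Y\supset\text{a neighbourhood of }y\longrightarrow\operatorname{Spec}k[u_1,u_2,u_3]_0.\tag{3}$$
It is étale at $y$, as one sees on completed local rings. This is a toric chart of the kind required in Theorem B.

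**Lemma 4.1.**

1. *We have $r\le3$. If $r=3$, then $y$ is toroidal.*
2. *If $r=2$ and $y$ is not toroidal, then $y$ is an lc centre, and analytically*
$$(W,w)\cong\{z_1z_2=G(u_1,u_2)\},\qquad G(0)=0,\quad G\ne0.$$
3. *If $r=1$ and $Y$ is plt at $y$, then $S=\{u_1=0\}$ is smooth or Du Val at $w$. If it is smooth, then $y$ is toroidal.*

*Proof.* We use adjunction in the following form [Ko, Definition–Theorem 2.3]: if $(T,S+\Delta)$ is semi-log-canonical and $S$ is Cartier, then $(S,\Delta|_S)$ is semi-log-canonical.

Suppose $r\ge2$. Applying adjunction twice shows that $C=\{u_1=u_2=0\}$ is a reduced nodal curve, and that $u_3\cdots u_r$ cuts out reduced smooth points on it. This proves (1).

Suppose $r=2$. If $C$ is smooth at $w$, then $y$ is toroidal. Otherwise $(u_1,u_2)$ is a flat deformation of a node, which gives the stated equation. We have $G\neq0$ because $W$ is normal. Intersections of lc centres are unions of lc centres, and the minimal lc centre through a point is normal there [Ka, 1.5 and 1.6]. So if $w$ were not an lc centre, $C$ would be smooth at $w$. This proves (2).

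In (3), $S$ is normal, klt and Gorenstein by adjunction [KM, Thm. 5.50]. Hence it is smooth or Du Val. If this Cartier divisor is smooth, so is $W$. ∎

In case (3), let $\mu(y)\ge0$ be the Milnor number of $(S,w)$. We call $y$ a *Du Val point* if $\mu(y)>0$.

**Lemma 4.2.** *Let $y$ be a closed boundary point of any model $Y$. Let $(W',w')\to(Y,y)$ be a finite surjection of normal analytic germs, étale off the boundary. Suppose the reduced preimage of the boundary is a Cartier divisor $\{\tau=0\}$ that is smooth or Du Val, with Milnor number $\mu'$. Then $y$ lies on a single boundary component, this component is $\mathbb Q$-Cartier at $y$, the model is plt at $y$, and $\mu(y)\le\mu'$.*

*Proof.* The germ $\{\tau=0\}$ is irreducible, so there is one component $D_1$. The norm of $\tau$ shows that $D_1$ is $\mathbb Q$-Cartier. The pair $(W',\{\tau=0\})$ is plt by inversion of adjunction, so $Y$ is plt at $y$.

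The pullback of $D_1$ is $e\{\tau=0\}$, where $e$ is the ramification index. Since this divisor is principal, the map lifts to the boundary cover $W$. After multiplying $\tau$ by a unit, we have $u_1=\tau^e$. The Milnor fibre of $\tau$ is then a finite unramified cover of the Milnor fibre of $u_1$. Their Euler characteristics are $1+\mu'$ and $1+\mu(y)$, so $\mu(y)\le\mu'$. ∎

## 5. Roots from nodes

**Proposition 5.1.** *In Lemma 4.1(2), assume that $Y$ is crepant over $Y_0$ and that $c(D_1)\ne c(D_2)$. If $G$ is not a monomial times a unit, then $R$ contains a number strictly between $c(D_1)$ and $c(D_2)$.*

*Proof.* Say $c(D_1)>c(D_2)$. The curve $G=0$ has a branch other than the axes. Parametrize it by
$$(u_1,u_2)=(\tau^p\zeta(\tau),\tau^q),\qquad\zeta(0)\ne0.$$
Replacing $\tau$ by $\tau^2$, we may assume $p,q\ge2$. Put
$$N=pN_1+qN_2,\qquad\nu=p\nu_1+q\nu_2,\qquad s_0=-\nu/N,\qquad\alpha=\nu_1+s_0N_1.$$
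Then $\nu/N$ lies strictly between the two ratios, and $\alpha>0$. Suppose $b(s_0)\ne0$. We will contradict (1).

*A parametrization.* Since $G(0)=0$ and $p,q\ge2$, we can write
$$G(v\tau^p\zeta(\tau),\tau^q)=(1-v)\,\tau^2\,G_1(v,\tau),$$
with $G_1$ holomorphic for $|v|<5$ and small $\tau$. Let $\mathcal B$ be the polydisc $|a|,|a'|<2$, $|\tau|<\varepsilon$. Put $v=1-aa'$, and define $\psi:\mathcal B\to W$ by
$$z_1=\tau a,\qquad z_2=\tau a'G_1(v,\tau),\qquad u_1=v\tau^p\zeta(\tau),\qquad u_2=\tau^q.$$
This map contracts $\{\tau=0\}$ to $w$.

The canonical sheaf of $W$ is generated by $du_1\wedge du_2\wedge dz_1/z_1$. Also $dv\wedge da/a=da\wedge da'$. So (2) gives
$$\psi^*f=e_1\tau^Nv^{N_1},\qquad\psi^*(f^{s_0}\omega)=e_2\,v^{\alpha-1}\frac{d\tau}\tau\wedge da\wedge da'.\tag{4}$$
Here $e_1,e_2$ are units on $\mathcal B$ that are constant on $\{\tau=0\}$. We use the branch $e_1^{s_0}\tau^{-\nu}v^{s_0N_1}$ of $f^{s_0}$, which is single-valued where $\operatorname{Re}v>0$ and $\tau\neq0$.

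*A chain.* For $\rho$ near $1$ and small $\varepsilon'>0$, consider the solid torus
$$\Gamma=\{|\tau|=\varepsilon',\ |a|\le\rho,\ a'=\bar a/\rho^2\}.$$
On $\Gamma$ we have $v=1-|a|^2/\rho^2\ge0$, and $\partial\Gamma=\Gamma\cap\{v=0\}$.

The map $\mathcal B\to Y_0$ lifts meromorphically to $Z$. The lift is holomorphic outside an analytic subset of $\{\tau v=0\}$ of dimension at most one. The components of this subset that are not contained in $\{\tau=0\}$ meet $\{\tau=0\}$ in a discrete set. Choose $\rho$ so that the circle $\{\tau=0,\ |a|=\rho,\ aa'=1\}$ avoids them. For small $\varepsilon'$, the lift is then holomorphic near $\Gamma$.

*Stokes' theorem.* Near $\partial\Gamma$, the preimage of $D_Z$ is $\{v=0\}$. By crepancy, $\pi^*L_{Y_0}$ pulls back there to $\nu_1\{v=0\}$. The last statement of Corollary 3.4 therefore gives
$$\psi^*\eta=v^{\nu_1}\Big(\eta_1+\frac{dv}v\wedge\eta_2\Big),$$
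with $\eta_1,\eta_2$ smooth near $\partial\Gamma$. The form $dv$ restricts to zero on the torus $\Gamma\cap\{v=\delta\}$. So the integral of $f^{s_0}\eta$ over that torus is $O(\delta^\alpha)$. Apply Stokes' theorem on $\Gamma\cap\{v\ge\delta\}$ and let $\delta\to0$. We obtain
$$\int_\Gamma\psi^*\big((1-fg)f^{s_0}\omega\big)=0.$$

On the other hand, $\psi^*(fg)$ is holomorphic and vanishes on $\{\tau=0\}$. By (4) and Cauchy's formula in $\tau$, the same integral is a nonzero constant times
$$\int_{|a|\le\rho}\big(1-|a|^2/\rho^2\big)^{\alpha-1}\,i\,da\wedge d\bar a>0.$$
This is a contradiction. ∎

## 6. Roots from Du Val points

We recall the classical deformation theory of Du Val singularities. Write $\mathbb C^2/\Gamma=\{P(z_1,z_2,z_3)=0\}$, where the $z_i$ are homogeneous invariants of degrees $w_i$. Then $P$ has weight $d=w_1+w_2+w_3-2$. A monomial basis $m_1,\dots,m_\mu$ of the Milnor algebra consists of elements of weight less than $d$. Put
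$$S_t=\Big\{P+\sum t_im_i=0\Big\}\subset\mathbb C^3,$$
and let $\Omega_t$ be its Poincaré residue form. We use the following theorem of Brieskorn, Slodowy and Looijenga [Br, Sl, Loo].

> The parameter space $\mathbb C^\mu$ is the quotient of the corresponding Cartan algebra $\mathfrak h$ by the Weyl group. If $\lambda\in\mathfrak h$ lies over $t$, then $S_t$ has only Du Val singularities, and $H_2$ of its minimal resolution is the negative definite root lattice. The exceptional curves form a basis of the system of roots vanishing at $\lambda$. Up to a nonzero constant, the period of $\Omega_t$ on a root $\beta$ is $\beta(\lambda)$.

If $t\ne0$, then $\lambda\neq0$. So the exceptional curves span a proper subspace, and the period is nonzero on its orthogonal complement. Rational classes in that complement can be represented away from the exceptional curves. Hence:

**(DV)** *For $t\ne0$, the singularities of $S_t$ are Du Val with Milnor number less than $\mu$, and $\Omega_t$ has a nonzero period on a compact $2$-cycle in the smooth locus of $S_t$.*

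**Proposition 6.1.** *Let $y$ be a Du Val point of an lc model $Y$ with $\mathbb Q$-Cartier boundary components. There is another such model $Y'\to Y$, an isomorphism outside $y$, whose exceptional locus is a prime divisor $E$ with $c(E)\in R$. Every closed point $y'\in E$ is toroidal, or is a Du Val point with $\mu(y')<\mu(y)$.*

*Proof.* We will blow up an ideal primary to $y$. Such an ideal is determined by its completion, so in constructing it we may replace $k$ by $k(y)$. Write $h=u_1$ and $(N,\nu)=(N_1,\nu_1)$.

*Coordinates.* Filter $\mathcal O_{S,w}$ by the order of vanishing on the smooth germ $(\mathbb C^2,0)$ that covers $S$. This cover is the universal cover of the punctured germ. So the filtration is intrinsic: it is defined over $k$ and is compatible with the $\Lambda$-grading. The graded ring is $k[z_1,z_2,z_3]/(P)$, with $P$ as above, and we can take the $z_i$ and $P$ homogeneous for $\Lambda$ as well.

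Lift the $z_i$ to $\Lambda$-homogeneous elements of $\mathcal O_{W,w}$. Then $(z,h)$ embeds the germ $W$ as a hypersurface $\Phi(z,h)=0$, where $\Phi$ is $\Lambda$-homogeneous and
$$\Phi(z,0)=P+\text{terms of higher weight}.$$
Put
$$\kappa=\min\Big\{\frac j{d-\operatorname{wt}(z^a)}\ :\ z^ah^j\text{ occurs in }\Phi,\ \operatorname{wt}(z^a)<d\Big\}>0.$$

Since $W$ is smooth off $\{h=0\}$, some power $h^M$ lies in the ideal generated by $\Phi$ and its partial derivatives. The exponent $M$ can be chosen independently of the lifts. On the $h$-axis, all these generators have order at least $\kappa-1$. Hence $\kappa\le M+1$; in particular, the set defining $\kappa$ is nonempty. Also $\kappa\in\frac1{d!}\mathbb Z$. We may therefore choose the lifts so that $\kappa$ is maximal.

Give $z_i$ weight $\kappa w_i$ and $h$ weight $1$. The initial form of $\Phi$ is a polynomial
$$\Phi_0=P+\sum_{j\ge1}h^jQ_j(z)$$
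of weight $\kappa d$. Successively for $j=1,2,\dots$, write $Q_j$ as a linear combination of the $m_i$ plus $\sum\gamma_l\,\partial P/\partial z_l$, respecting both gradings, and substitute $z_l\mapsto z_l-h^j\gamma_l$. These finitely many substitutions only change the lifts, and they preserve the weights. Afterwards
$$\Phi_0(z,1)=P+\sum t_im_i.$$
If $t=0$, then $\Phi_0=P$ and the new lifts have a larger $\kappa$. So $t\ne0$.

*The blow-up.* Write $\kappa=p/q$. For sufficiently divisible $l$, the elements $z_i^{l/(pw_i)}$ and $h^{l/q}$ lie in $\mathcal O_{Y,y}$ and generate an ideal primary to $y$. Let $Y'$ be its normalized blow-up. Near the exceptional locus, $Y'$ is a finite quotient of the weighted blow-up of $W$.

The charts of this weighted blow-up are obtained by substituting
$$z_i=\tau^{pw_i}z_i',\qquad h=\tau^qh',$$
setting one of $z_1',z_2',z_3',h'$ equal to $1$, and taking the hypersurface $\tau^{-pd}\Phi=0$. Their maps to $Y'$ are finite surjections on germs, étale off the boundary, and their images cover the exceptional locus. In each chart that locus is given by $\tau=\Phi_0(z',h')=0$. The polynomial $\Phi_0$ is irreducible because $P$ is, so the exceptional locus is a prime divisor $E$.

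There are two kinds of points on $E$.

- **Points with $h'=0$.** Use a chart $z_i'=1$. There $\{\tau=h'=0\}$ is the smooth curve $\{P=0,\ z_i=1\}$. So the chart is smooth and its boundary $\tau h'=0$ is snc. The image point is therefore lc and is not an lc centre. It lies on two boundary components, which are $\mathbb Q$-Cartier by taking norms. It is toroidal by Lemma 4.1(2).
- **Points in the chart $h'=1$.** The boundary there is $\{\tau=0\}=S_t$. By (DV) and Lemma 4.2, the image point $y'$ is plt with $\mu(y')<\mu(y)$.

*The root.* In the chart $h'=1$, formula (2) and $\sum w_i-d=2$ give
$$f=e_1\tau^{qN},\qquad\omega=e_2\,\tau^{q\nu+2p}\,\frac{d\tau}\tau\wedge\Omega'.$$
Here $\Omega'$ is the relative residue form, which restricts to $\Omega_t$. The units $e_1,e_2$ are pulled back from the germ $(W,w)$. So they have logarithms and are constant on $S_t$.

Ramification multiplies the order of $f$ and the logarithmic order of $\omega$ by the same integer. Hence
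$$c(E)=\frac{q\nu+2p}{qN}.$$
For $s_0=-c(E)$, the function $f^{s_0}=e_1^{s_0}\tau^{-q\nu-2p}$ is single-valued. Along the smooth locus of $S_t$, the form $(1-fg)f^{s_0}\omega$ has a simple pole, for any regular $g$. Its residue is a nonzero constant multiple of $\Omega_t$.

The integral of this form over the Leray tube around the cycle in (DV) is therefore nonzero. The tube is a compact cycle that maps into $U$, so (1) cannot hold. Thus $b(s_0)=0$. ∎

## 7. Proof of Theorem B

By Theorem C, the model $Y_0$ is admissible. We modify it while keeping it admissible.

**Step 1: separate the ratios.** Let $Y$ be admissible and crepant over $Y_0$, and let $c\in R$. Choose $l>0$ such that $B=l(L_Y-cF_Y)$ is Cartier. Let $Y'$ be the normalized blow-up of the fractional ideal $\mathcal O_Y+\mathcal O_Y(-B)$. Locally, it is the normalized closure of the graph of $\varphi:Y\dashrightarrow\mathbb P^1$, where $\varphi$ is an equation of $B$.

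For dimension reasons, an exceptional divisor $E$ maps onto $C\times\mathbb P^1$ for some curve $C\subset Y$. Thus $\operatorname{ord}_E\varphi=0$, and $C$ lies on both a zero and a pole of $\varphi$.

An lc surface pair with two reduced boundary branches is locally a cyclic quotient of the plane with its coordinate axes [KM, Thm. 4.15]. So over the generic point of $C$ the blow-up is toric, and hence crepant. It follows that $Y'\to Y$ is crepant. Then $\operatorname{ord}_E\varphi=0$ says that $c(E)=c$. So $Y'$ is admissible.

Near each point of $Y'$, either $\varphi$ or $1/\varphi$ is regular. So one of $\pm(L_{Y'}-cF_{Y'})$ is effective near that point. This property persists under further crepant modifications.

Do this for each $c\in R$ in turn. We obtain an admissible model $Y_1$, crepant over $Y_0$, such that the ratios at each boundary point take either one value or two *consecutive* values of $R$. Let $\Sigma\subset Y_1$ be the set of points with two values. It is closed and has dimension at most one.

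**Step 2: make the model dlt away from $\Sigma$.** Take a crepant $\mathbb Q$-factorial dlt model over $Y_1$. Let $B$ be the sum of its boundary components that map into $\Sigma$. For $0<\delta\ll\varepsilon\ll1$, the boundary $D-\varepsilon F+\delta B$ is klt, and
$$K+D-\varepsilon F+\delta B\sim_{\mathbb Q}\delta B\quad\text{over }Y_1.$$
Run its minimal model program over $Y_1$. Every contracted curve lies in the transform of $B$, so nothing changes over $Y_1\setminus\Sigma$. At the end, the transform of $B$ is effective, exceptional and nef over $Y_1$. By the negativity lemma it is zero.

We obtain a crepant $\mathbb Q$-factorial model $Y_2\to Y_1$ that is dlt over $Y_1\setminus\Sigma$ and has no divisor mapping into $\Sigma$. Near each boundary point of $Y_1\setminus\Sigma$, we have $L_{Y_1}=cF_{Y_1}$ for some $c\in R$. By crepancy, $Y_2$ is admissible.

**Step 3: every closed boundary point $y$ of $Y_2$ is toroidal or Du Val.**

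Suppose first that $y$ is not over $\Sigma$, so that $Y_2$ is dlt at $y$. If $r=1$, it is plt there. If $r=2$, then $y$ is not an lc centre. In all cases Lemma 4.1 gives the claim.

Now suppose $y$ lies over a point $y_1\in\Sigma$ with ratios $c'<c''$. Near $y_1$, the $\mathbb Q$-Cartier divisors $L_{Y_1}-c'F_{Y_1}$ and $c''F_{Y_1}-L_{Y_1}$ are effective and pass through $y_1$. Their pullbacks are effective and pass through $y$. Since $Y_2$ is admissible, the ratios at $y$ are exactly $c'$ and $c''$. In particular, every point over $\Sigma$ lies on at least two components.

Suppose such a $y$ is not toroidal. By Lemma 4.1, $r=2$ and $W=\{z_1z_2=G(u_1,u_2)\}$. No element of $R$ lies strictly between $c'$ and $c''$. So Proposition 5.1 shows that $G$ is a monomial times a unit.

Since $G(0)=0$, we may assume that $u_1$ divides $G$. Then the surface $\{u_1=0\}$ has equation $z_1z_2=0$, and it is non-normal along the $u_2$-axis. But the points of this axis other than $w$ lie over $D_1$ alone, and hence not over $\Sigma$. There the pair is plt, so $\{u_1=0\}$ is normal. This contradiction proves the claim.

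**Step 4: remove the Du Val points.** Apply Lemma 4.2 to the other points of a boundary cover. It shows that each toroidal or Du Val point has a Zariski neighbourhood containing no other Du Val point. So there are finitely many Du Val points.

Apply Proposition 6.1 to each of them, and repeat. The model stays admissible, and the largest value of $\mu$ drops in each round. We end with an admissible model $V$ all of whose closed boundary points are toroidal. The charts (3) complete the proof. ∎

## 8. Proof of Theorem A

The computations on toric charts are standard; compare [BN].

**Motivic and topological zeta functions.** By additivity we may assume that $X$ is affine. For the local statement, shrink $X$ so that $b_{\mathfrak a}=b_{\mathfrak a,x}$. Take $V$ from Theorem B.

Partition the fibre over $x$, or all of $V$ in the global case, into constructible pieces $Q$. Choose them so that each lies in $U$ or in one chart (3). Pieces in $U$ contribute constants. By the change of variables formula [DL], the contribution of any other $Q$ can be computed on any log resolution of its chart.

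Let $\sigma$ be the cone of the chart, with primitive generators $v_1,v_2,v_3$. Define linear functions $(N,\nu)$ with value $(N_i,\nu_i)$ on $v_i$ for $i\le r$, and value $(0,1)$ on $v_i$ for $i>r$.

A regular subdivision of $\sigma$ that keeps its regular faces gives a log resolution. The divisor of a primitive vector $v$ has data $(N(v),\nu(v))$. Divisors with data $(0,1)$ may be included in the defining formula, because their factor is $1$.

For a face $\rho$ of $\sigma$, let $Q_\rho$ be the part of $Q$ over the corresponding orbit. If a cone $\rho'$ of the subdivision has its interior in the interior of $\rho$, its stratum over $Q$ is $Q_\rho\times\mathbb G_m^{\dim\rho-\dim\rho'}$. So the coefficient of $\mathbb L^{-3}[Q_\rho]$ in the zeta function is
$$(\mathbb L-1)^{\dim\rho}\sum_{v\in\operatorname{relint}\rho}\mathbb L^{-\nu(v)}T^{N(v)}=P_\rho(\mathbb L^{-1},T)\prod_{v_i\in\rho}\frac{\mathbb L-1}{1-\mathbb L^{-\nu(v_i)}T^{N(v_i)}}.$$
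The sum runs over lattice points. The polynomial $P_\rho$ is the same sum restricted to the points $\sum\lambda_iv_i$ with $0<\lambda_i\le1$.

The factors with $i>r$ equal $\mathbb L$. Thus the resulting formula for this coefficient holds in $\mathbb Z[\mathbb L^{\pm1}][[T]]$, and no completion of $\mathcal M_{\mathbb C}$ is needed. The remaining denominators have $\nu_i/N_i\in R$. This proves the motivic statement.

Setting $T=\mathbb L^{-s}$ and letting $\mathbb L\to1$ in each coefficient shows that $Q$ contributes
$$\sum_\rho\chi(Q_\rho)\,P_\rho(1,1)\prod_{v_i\in\rho}\frac1{\nu(v_i)+N(v_i)s}$$
to the topological zeta function. This proves (1).

**$p$-adic zeta functions.** Embed $K$ in $\mathbb C$ as an abstract field, and apply Theorem B over $K$. The map $V(K)\to K^3$ is proper. So the integral is a finite sum of integrals over small compact open subsets of $V(K)$. Those contained in $U(K)$ give entire functions. By (3), each of the others is identified with an open subset of the $K$-points of a toric variety $\operatorname{Spec}K[u_1,u_2,u_3]_0$.

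Let $\phi$ be the quotient map from $\mathbb A^3$ to this variety. It is an isogeny on the tori. Hence the $K$-points of the target torus form finitely many cosets $t\cdot\phi((K^\times)^3)$. Pull the integral back along the proper maps $u\mapsto t\cdot\phi(u)$.

The local generator of $\mathfrak a$ becomes a unit times $\prod_{i\le r}u_i^{N_i}$. The form $dx$ becomes a unit times $\prod_{i\le r}u_i^{\nu_i-1}du$. Absolute values and characters of units are locally constant. So the zeta function is a finite combination, with entire coefficients, of integrals
$$\int_{K^3}\Psi'(u)\prod_{i\le r}\chi_i(\operatorname{ac}u_i)\,|u_i|^{N_is+\nu_i-1}\,|du|,$$
where $\Psi'$ is a Schwartz–Bruhat function and the $\chi_i$ are characters. Their poles have real parts among the numbers $-\nu_i/N_i$, which are roots of $b_{\mathfrak a}$. ∎

## 9. Proof of Corollary D

We use the notation $\bar\beta_k,n_k,N_k,M_k$ of [MMVV]. Let $\mathcal C\subset\mathbb C^{g+1}$ be the monomial curve. By [MVV], the poles of its motivic zeta function are $-g$ and $-c_1,\dots,-c_g$, where
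$$c_k=\frac1{n_k\bar\beta_k}\Big(\sum_{l=0}^k\bar\beta_l-\sum_{l=1}^{k-1}n_l\bar\beta_l\Big)+k-1+\sum_{l>k}\frac1{n_l}.$$
By Theorem C, it suffices to show that $g,c_1,\dots,c_g$ occur as ratios on $Y_0$.

Here $X^+\subset\mathbb C^{g+1}\times\mathbb P^{g-1}$ is normal and $L_{X^+}=gF_{X^+}$. This gives the ratio $g$. The general fibre of $X^+\to\mathbb P^{g-1}$ is the generic embedding surface $S$ of [MMVV, §4]. By generic smoothness, the general fibre of $Y_0\to\mathbb P^{g-1}$ is the log canonical modification of $(S,\mathcal C)$. A curve on it with multiplicity $N$ and log discrepancy $a$ comes from a divisor of $Y_0$ with ratio $g+a/N$.

We claim that this modification is the $\mathbb Q$-resolution $\hat S$ of [MMVV, §5]. By [MMVV, §6], the open part of its exceptional divisor $\mathcal E_k$ has Euler characteristic $-n_k\bar\beta_k/N_k$. Apart from its intersections with other boundary curves, $\mathcal E_k$ has $\bar\beta_k/M_k$ special points, each with local group of order $N_k/M_k$. For $k=1$ it also has $\bar\beta_0/M_0$ points of order $N_1/M_0$.

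Let $\hat D$ be the reduced total transform of $\mathcal C$. Adjunction gives
$$(K_{\hat S}+\hat D)\cdot\mathcal E_1=\frac{(n_1-1)\bar\beta_1-\bar\beta_0}{N_1}>0,\qquad(K_{\hat S}+\hat D)\cdot\mathcal E_k=\frac{(n_k-1)\bar\beta_k}{N_k}>0\quad(k\ge2).$$
The components of $\mathcal E_k$ are isomorphic and carry the same special points, so each has positive degree. Since $(\hat S,\hat D)$ is lc, the claim follows.

It remains to compute the ratio $c_k'$ belonging to $\mathcal E_k$. Up to scaling, the first blow-up has weights $1/n_l$, and the $g-1$ equations of $S$ and the equation of $\mathcal C$ all have weight $1$. So
$$c_1'=\sum_{l=0}^g\frac1{n_l}=c_1.$$
For $k\ge2$, put $\delta_k=n_k\bar\beta_k-n_{k-1}\bar\beta_{k-1}$. The $k$th blow-up has weights $(1,\delta_k/n_k,\dots,\delta_k/n_g)$. The $g-k$ equations of the surface and the equation of the strict transform of $\mathcal C$ all have weight $\delta_k$. Hence
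$$n_k\bar\beta_k\,c_k'=n_{k-1}\bar\beta_{k-1}\,c_{k-1}'+\delta_k\Big(k-1+\sum_{l\ge k}\frac1{n_l}\Big).$$
The $c_k$ satisfy the same recursion, so $c_k'=c_k$ for all $k$. ∎
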